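\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Decomposition for log Fano pairs]{Decomposition of the diagonal and eigenvalues of Frobenius for log Fano pairs}
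\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a normal projective pair in characteristic $0$ with $-(K_X+\Delta)$ nef and big, and with arbitrary singularities. We show that if its non-klt locus is not empty, then the motive with compact supports of the complement is divisible by the Lefschetz motive. In every characteristic, we prove the same for the complement of a nef divisor $D$ in a smooth projective variety with $-(K+D)$ ample, and for a class of smooth affine varieties. Bloch, Esnault and Levine had treated hypersurfaces of degree $\le n$ in $\P^n$. We answer their question on singular Fano varieties, and we show that, for subschemes of $\P^n$, divisibility by higher powers of the Lefschetz motive is decided by the generic complete intersection.
\end{abstract}
\maketitle

\section{Introduction}

Let $U$ be a variety over $\F_q$. By the trace formula, $|U(\F_q)|$ is divisible by $q^\kappa$ as soon as the eigenvalues of Frobenius on $H^*_c(\overline U,\Q_\ell)$ are. The basic example is the complement of a subscheme of $\P^n$ given by equations of degrees $d_1\ge\dots\ge d_r$ with
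\begin{equation}\label{AK}
\kappa d_1+d_2+\dots+d_r\le n .
\end{equation}
Here the congruence is the theorem of Ax and Katz \cite{Ka}, and Esnault and Katz \cite{EK} deduced from it the divisibility of the eigenvalues. One expects such divisibility to come from algebraic cycles. For smooth Fano varieties and $\kappa=1$, Esnault \cite{Es} obtained it from the decomposition of the diagonal of \cite{BSr}.

Bloch, Esnault and Levine \cite[Theorem 1.1]{BEL} found a decomposition of the diagonal for $U=\P^n\setminus X$, where $X$ is any hypersurface of degree $d\le n$. They construct an alteration $(\P,Y)\to(\P^n,X)$ and a divisor $A\subset\P$ meeting the strata of $Y$ properly. They show that the class of the diagonal dies in the motivic cohomology of $(\P\setminus A)\times U$ relative to $Y$. They ask whether the same is true for every singular Fano variety $X$, and what the statement should be for $\kappa\ge2$.

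We use the following formulation. Let $h_c(U)$ be the cohomological motive with compact supports of a $k$-scheme $U$, with rational coefficients. Let $\sN^\kappa(k)$ be the thick subcategory generated by all the $h_c(W\times\A^\kappa)$. Its objects are the motives divisible by the $\kappa$-th power of the Lefschetz motive. We call $U$ {\em negligible} if $h_c(U)\in\sN^1(k)$. We call a projective scheme $X$ {\em acyclic} if the cone of $h_c(\Spec k)\to h_c(X)$ lies in $\sN^1(k)$. Equivalently, $\P^N\setminus X$ is negligible for some, and then any, embedding.

The theorem of \cite{BEL} shows that their $U$ is negligible. Indeed, it factors the identity of $h_c(U)$ through the motive of $(\P,Y)$ with supports in $A$, and this motive lies in $\sN^1(k)$. It is this form of the theorem that we extend; we do not keep track of the cycle complex with modulus used in \cite{BEL}. The notion has a concrete meaning. Suppose $U$ is the complement of a strict normal crossing divisor in a smooth projective variety $Y$, with strata $E^{(a)}$ of codimension $a$. By Bondarko and Sosnilo \cite{BSo}, $U$ is negligible if and only if
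\[
\cdots\to CH_0(E^{(2)}_\Omega)_\Q\to CH_0(E^{(1)}_\Omega)_\Q\to CH_0(Y_\Omega)_\Q\to0
\]
is exact for a universal domain $\Omega$. All these notions are insensitive to extension of $k$, so we take $k$ algebraically closed unless we say otherwise.

Our main result is a motivic form of Nadel's vanishing theorem. A {\em pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. We write $\Nklt(X,\Delta)$ and $\Nlc(X,\Delta)$ for its non-klt and non-lc loci.

\begin{thm}\label{thm:nadel}
Let $(X,\Delta)$ be a projective pair in characteristic $0$ with $-(K_X+\Delta)$ nef and big, and let $Z=\Nklt(X,\Delta)$. If $Z\ne\emptyset$, then $X\setminus Z$ is negligible. If $Z=\emptyset$, then $X$ is acyclic.
\end{thm}

The case of \cite{BEL} is $X=\P^n$ with $\Delta$ a hypersurface of degree $\le n$. We prove the theorem for all the fibres of a morphism (Theorem \ref{thm:rel}). The next result contains the case of \cite{BEL} in every characteristic.

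\begin{thm}\label{thm:any}
Let $P$ be a smooth connected projective variety over $k$, of any characteristic.
\begin{enumerate}
\item Let $D_1,\dots,D_r$, $r\ge1$, be nonzero effective nef divisors such that $-(K_P+\sum D_i)$ is ample. Then $P\setminus\bigcap D_i$ is negligible and $\bigcap D_i$ is acyclic.
\item Let $D$ be an effective divisor with the same support as an ample effective divisor. Suppose that $P$ has a covering family of curves $C$ with $(K_P+D)\cdot C<0$. Then $P\setminus D$ is negligible.
\end{enumerate}
\end{thm}

The divisors need not move, and may be reducible or nonreduced. In (2), $P$ need not be Fano or rationally connected.

A singular Fano variety in the sense of \cite{BEL} is a geometrically connected projective Cohen--Macaulay variety whose anticanonical class is $\Q$-Cartier and ample. The question whether it has a decomposition of the diagonal, and hence a rational point over a finite field, has the following answer.

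\begin{thm}\label{thm:fano}
\begin{enumerate}
\item Let $(X,\Delta)$ be a projective pair in characteristic $0$ with $-(K_X+\Delta)$ ample. Then $X$ is acyclic if and only if $\Nlc(X,\Delta)$ is empty or acyclic.
\item In characteristic $0$, every connected projective semi-log-canonical pair with $-(K_X+\Delta)$ ample is acyclic.
\item Over every finite field there is a geometrically normal and connected Gorenstein projective fourfold with $-K$ ample which has no rational point.
\end{enumerate}
\end{thm}

For $\kappa\ge2$, we show that singularities add no difficulty.

\begin{thm}\label{thm:kappa}
Let $d_1\ge\dots\ge d_r\ge2$ with $d_1\ge3$, and let $1\le\kappa\le n-r$. The following are equivalent.
\begin{enumerate}
\item The generic complete intersection of these degrees in $\P^n$ has $CH_i\otimes\Q=\Q$ for $i<\kappa$, over a universal domain containing $k$ and its coefficients.
\item For every field $k'\supset k$ and every $X\subset\P^n_{k'}$ defined by forms of these degrees, $h_c(\P^n\setminus X)\in\sN^\kappa(k')$.
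\end{enumerate}
Both hold if $\sum_i\binom{d_i+\kappa-1}{\kappa}\le n$.
\end{thm}

The cohomological consequences are the expected ones.

\begin{cor}\label{cor:coh}
Suppose $h_c(U)\in\sN^\kappa(k)$.
\begin{enumerate}
\item If $k=\C$, then ${\rm gr}^i_FH^*_c(U)=0$ for $i<\kappa$.
\item If $k=\F_q$, the eigenvalues of the geometric Frobenius on $H^*_c(\overline U,\Q_\ell)$ are divisible by $q^\kappa$ as algebraic integers.
\end{enumerate}
In particular, if the data of Theorem \ref{thm:any}(1) are defined over $\F_q$, then $|(\bigcap D_i)(\F_q)|\equiv1\pmod q$.
\end{cor}

We now compare with earlier work. Fakhruddin and Rajan \cite[Corollary 1.5]{FR} proved the last congruence for very ample $D_i$, by moving them to general position. Fakhruddin \cite{Fa} obtained higher congruences in families from a hypothesis on the Chow groups of the fibres; Theorem \ref{thm:kappa} is a statement on motives and uses only the generic fibre. In the situation of Theorem \ref{thm:nadel}, rational chain connectedness modulo $Z$ is due to Zhang \cite{Zh} and Hacon--McKernan \cite{HM}, and Fujino \cite{Fu3} extended it to quasi-log schemes. This controls only the right end of the complex displayed above. Nakamura and Tanaka \cite{NT} and Nakamura \cite{Na} proved analogues for the Witt vector cohomology of threefolds in characteristic $p>5$. De Fernex, Koll\'ar and Xu \cite{dFKX} used the minimal model program to contract dual complexes. Burke \cite{Bu1} recently refined their method to complexes of zero-cycles, for rationally connected fibrations between varieties of klt type; see also the introduction of \cite{Bu2}. In that form the {\em klt} statements below (Proposition \ref{prop:klt} and Lemma \ref{lem:empty}) are his. We include short proofs because they are part of our induction. To our knowledge the case $Z\ne\emptyset$ is new.

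To prove Theorem \ref{thm:nadel}, we arrange a minimal model program in which every extremal ray is positive on a component of the reduced boundary, as in \cite{dFKX} and \cite{NT}. Each step then deletes a negligible closed subset from the complement of the boundary, and at the end nothing is left. For Theorem \ref{thm:any} we replace the maximally tangent lines of \cite{BEL} by trees of rational curves which meet $D$ in one point. They are found by a logarithmic bend and break in the spirit of Keel and McKernan \cite{KMc}, and their limits are controlled as in Gathmann's relative stable maps \cite{Ga}. Theorem \ref{thm:kappa} uses the computation of cycles on the square of the universal family, an idea of Chatzistamatiou \cite{Ch} and Voisin \cite{Vo}.

Two natural statements are not proved here. One is Theorem \ref{thm:nadel} in positive characteristic, beyond the cases given by Theorem \ref{thm:any}. The other is Theorem \ref{thm:kappa}(2) in the whole range \eqref{AK} for $\kappa\ge2$. By that theorem, it is equivalent to the conjectured triviality of the small Chow groups of generic complete intersections.

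\section{The proof of Theorem \ref{thm:nadel}}

Schemes are quasi-projective over a field. For $p:X\to S$ put $h_c(X/S)=p_!\one_X$, a constructible motive over $S$ with rational coefficients. Let $\sN^\kappa(S)$ be the thick subcategory generated by the $h_c(W\times\A^\kappa/S)$, for all $S$-schemes $W$. We say that $X$ is {\em negligible over $S$} if $h_c(X/S)\in\sN^1(S)$. A projective morphism $p$ is {\em acyclic} if the cone of $\one_S\to p_*\one_X$ lies in $\sN^1(S)$. The following properties hold in any characteristic. They are proved in section \ref{sec:mot}.

\begin{itemize}
\item[(P1)] Both notions can be tested on geometric fibres, and are insensitive to extension of the ground field. If $X$ is negligible over $S$, it is negligible over $T$ for any $S\to T$.
\item[(P2)] Let $Z\subset X$ be closed. If two of $X$, $Z$, $X\setminus Z$ are negligible, so is the third. If $X$ is projective, any two of the statements ``$X$ is acyclic'', ``$Z$ is acyclic'', ``$X\setminus Z$ is negligible'' imply the third.
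\item[(P3)] Let $X\to Y$ be an acyclic morphism of $S$-schemes. Then $X$ is negligible over $S$ if and only if $Y$ is. If $Y\to S$ is projective, then $X\to S$ is acyclic if and only if $Y\to S$ is.
\item[(P4)] Let $f:Y\to X$ be projective and surjective, with $X$ smooth and connected. If $Y$ is negligible, so is $X$. If $Y$ is smooth and connected and the geometric generic fibre is rationally chain connected, then $f$ is acyclic.
\end{itemize}

For the rest of this section the characteristic is $0$. A {\em contraction} is a projective morphism $f:X\to T$ of normal varieties with $f_*\sO_X=\sO_T$. A variety is of {\em klt type} if it locally carries a klt pair. We use the negativity lemma \cite[3.39]{KM}, adjunction for dlt pairs \cite[\S4.2]{Ko3}, and the following results.

\begin{itemize}
\item[(F1)] Let $(Y,B)$ be a $\Q$-factorial dlt pair, projective over $T$. Suppose $B\sim_{\Q,T}B'$, with $(Y,B')$ klt and $B'$ big over $T$. Then a $(K_Y+B)$-minimal model program with scaling over $T$ ends with a minimal model or a Mori fibre space. All the models that occur satisfy the same hypotheses (\cite[Corollary 1.4.2]{BCHM}, \cite[3.44]{KM}).
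\item[(F2)] If $f:X\to T$ is a contraction and $-(K_X+\Delta)$ is $f$-ample, the geometric fibres of $\Nklt(X,\Delta)\to T$ are connected or empty \cite[17.4]{Ko1}.
\item[(F3)] Let $f:X\to T$ be a contraction, with $(X,\Delta)$ klt and $-(K_X+\Delta)$ nef and big over $T$. Then the geometric generic fibre is rationally connected \cite{Zh,HM}. Moreover $T$ is of klt type. For this, take $T$ affine, complete $\Delta$ to a klt boundary $\Delta'$ with $K_X+\Delta'\sim_\Q0$, and apply \cite[Theorem 1.10]{Fu3} to the resulting quasi-log structure on $T$.
\item[(F4)] Let $x$ be a closed point of an affine klt pair $(X,\Delta)$ of dimension $\ge2$. There is a birational contraction $\mu:X'\to X$ such that $S=\mu^{-1}(x)$ is a $\Q$-Cartier prime divisor, $(X',S+\mu^{-1}_*\Delta)$ is plt, and its log canonical class is anti-ample over $X$ \cite[Lemma 1]{Xu}.
\end{itemize}

We also use the following remark. If $N$ is an effective $\Q$-Cartier divisor and $-N$ is nef for a contraction, then every fibre which meets $N$ is contained in $N$. Otherwise some curve in the fibre would meet $N$ properly.

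\begin{thm}\label{thm:rel}
Let $f:X\to T$ be a contraction and $(X,\Delta)$ a pair with $-(K_X+\Delta)$ nef and big over $T$. Put $Z=\Nklt(X,\Delta)$ and let $t$ be a geometric point of $T$. If $Z_t\neq\emptyset$, then $X_t\setminus Z_t$ is negligible. If $Z_t=\emptyset$, then $X_t$ is acyclic.
\end{thm}

\begin{prop}\label{prop:klt}
A projective birational morphism $W\to X$ between varieties of klt type is acyclic.
\end{prop}

Theorem \ref{thm:nadel} is the case $T=\Spec k$. We prove both statements together, by induction on $n=\dim X$. They are trivial for $n=0$, and we assume them in dimension $<n$.

\begin{lem}\label{lem:bdry}
Let $(Y,B)$ be a $\Q$-factorial dlt pair of dimension $n$, and $g:Y\to Y'$ a contraction with $-(K_Y+B)$ $g$-ample. Then the nonempty geometric fibres of $E=\lfloor B\rfloor\to Y'$ are acyclic.
\end{lem}

\begin{proof}
We use induction on the number of components of $E$. Write $E=E'+S$ with $S$ prime. Slightly lowering some coefficients of $B$ preserves the hypotheses. Hence the lemma holds for $E'$, and by (F2) the fibres $S_y$ and $E_y$ are connected or empty. We may assume $S_y\neq\emptyset$.

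By adjunction, $S$ is normal, $(K_Y+B)|_S=K_S+B_S$, and $\Nklt(S,B_S)=S\cap E'$. The fibre $S_y$ is a single fibre of the Stein factorization of $S\to Y'$. So Theorem \ref{thm:rel} in dimension $n-1$ applies to it. If $S_y$ meets $E'_y$, then $E_y\setminus E'_y=S_y\setminus E'_y$ is negligible, and $E_y$ is acyclic by (P2). If not, connectedness gives $E_y=S_y$, and $S_y$ is acyclic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:klt} in dimension $n$]
The case $n=1$ is trivial. By (P3) we may assume that $W$ is smooth. By (P1) it is enough to show that $W_x$ is acyclic for a closed point $x$, and we may assume that $(X,\Delta)$ is affine and klt. Any two resolutions are dominated by a third. So by (P3) and (P4) we are free to choose $W$.

Take $S\subset X'$ as in (F4), and let $\pi:W\to X'$ be a log resolution of $(X',S+\mu_*^{-1}\Delta)$. Write
\[
K_W+\Theta=\pi^*(K_{X'}+S+\mu_*^{-1}\Delta).
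\]
The exceptional divisors have coefficient $<1$ in $\Theta$. Define a boundary $B$ as follows. The components of $\pi^*S$ have coefficient $1$. The other exceptional divisors have a coefficient in $(0,1)$ larger than their coefficient in $\Theta$. The remaining divisors have the same coefficient as in $\Theta$. Then $B-\Theta$ is effective, and its support is the union of all the exceptional divisors.

The pair $(W,B-\epsilon\pi^*S)$ is klt for small $\epsilon>0$. So by (F1) we can run a $(K_W+B)$-minimal model program over $X'$. On each model $Y$, the divisor $E=\lfloor B\rfloor$ is the support of the pull-back of $S$, that is, $E=Y_x$ as sets. By the negativity lemma the last model is small over $X'$. On it, $E$ is the strict transform of $S$, and by adjunction it carries a klt pair whose anti-log-canonical class is nef and big. Thus the last $Y_x$ is acyclic, by induction.

It remains to see that acyclicity of $Y_x$ is unaffected by a step
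\[
Y\xrightarrow{\ g\ }Y'\xleftarrow{\ g^+\ }Y^+
\]
attached to an extremal ray $R$. By (P1) and (P3), it suffices to show that $Y_y$ and $Y^+_y$ are acyclic for every geometric point $y$ of $Y'_x$. For $Y_y=E_y$ this is Lemma \ref{lem:bdry}. The fibre $Y^+_y$ is a point unless the step is a flip and $\dim Y_y>0$, which we now assume.

The pull-back of $S$ has degree $0$ on $R$. So either some component of $E$ is positive on $R$, or all components have degree $0$. In both cases there is a component $S_0$ with $S_0\cdot R\ge0$ which meets $Y_y$. Its transform $S_0^+$ meets $Y^+_y$, and $-S_0^+$ is $g^+$-nef. Hence $Y^+_y\subset S_0^+$.

Let $V$ be the normalization of $g(S_0)=g^+(S_0^+)$. Lower the coefficients of the other components of $E$ slightly. By (F2), $S_0\to g(S_0)$ has connected fibres, so $V\to g(S_0)$ is bijective on geometric points. By adjunction and (F3), $V$ is of klt type, and by adjunction so is $S_0^+$. The birational morphism $S_0^+\to V$ is therefore acyclic, by induction, and $Y_y^+$ is one of its fibres.
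\end{proof}

\begin{lem}\label{lem:empty}
Theorem \ref{thm:rel} holds in dimension $n$ when $Z_t=\emptyset$.
\end{lem}

\begin{proof}
Shrinking $T$, we may assume that $(X,\Delta)$ is klt. Choose projective resolutions $W\to X$ and $T'\to T$ such that $f$ lifts to a morphism $W\to T'$. The resolutions are acyclic by (F3) and Proposition \ref{prop:klt}. The morphism $W\to T'$ is acyclic by (F3) and (P4). By (P3), $W\to T$ and then $f$ are acyclic.
\end{proof}

\begin{lem}\label{lem:step}
Let $(Y,B)$ be a $\Q$-factorial dlt pair of dimension $n$, projective over $T$, and put $E=\lfloor B\rfloor$. Let $g:Y\to Y'$ contract a $(K_Y+B)$-negative extremal ray $R$ over $T$. Suppose $S\cdot R>0$ for some component $S$ of $E$.
\begin{enumerate}
\item If $g$ is of fibre type, then $Y\setminus E$ is negligible over $T$.
\item If $g$ is birational, let $(Y^+,B^+)$ be the next model and $E^+=\lfloor B^+\rfloor$. Then $Y^+\setminus E^+$ is isomorphic to an open subset of $Y\setminus E$ whose complement is negligible over $T$. The images of $E$ and $E^+$ in $T$ are equal.
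\end{enumerate}
\end{lem}

\begin{proof}
All the fibres $Y_y$ are acyclic: lower the coefficients of $E$ and apply Lemma \ref{lem:empty}. For $y\in g(E)$, the fibre $E_y$ is acyclic by Lemma \ref{lem:bdry}. By (P1) and (P2),
\[
G=g^{-1}(g(E))\setminus E
\]
is negligible over $Y'$, hence over $T$. Every positive-dimensional fibre of $g$ meets $S$. In case (1) this gives $G=Y\setminus E$.

In case (2), let $g^+:Y^+\to Y'$ be the flipped contraction, or the identity if $g$ is divisorial. Both $g$ and $g^+$ are isomorphisms outside the image of the exceptional locus of $g$, and this image lies in $g(S)$. The divisor $S$ is not exceptional, and $-S^+$ is $g^+$-nef. So $S^+$ contains every fibre of $g^+$ over $g(S)$. Hence $E^+=(g^+)^{-1}(g(E))$, and
\[
Y^+\setminus E^+\cong Y'\setminus g(E)\cong(Y\setminus E)\setminus G. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel} in dimension $n$]
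It remains to treat the case $Z_t\ne\emptyset$. We may assume that $T$ is affine and, by (P1), that $t$ is a closed point.

By Kodaira's lemma there is an effective $\Q$-Cartier divisor $G$ such that $-(K_X+\Delta+\epsilon G)$ is ample for $0<\epsilon<1$. Choose a log resolution $\pi:W\to X$ of $(X,\Delta+G)$ carrying an effective exceptional divisor $F$ with $-F$ $\pi$-ample. Write $K_W+\Delta_W=\pi^*(K_X+\Delta)$. Let $E$ be the sum of the components of $\Delta_W$ with coefficient $\ge1$, so that $\pi(E)=Z$. For rational numbers $1\gg\epsilon\gg\epsilon'\gg\epsilon''>0$, put
\[
\Gamma=\Delta_W+\epsilon\pi^*G+\epsilon'F+\epsilon''E .
\]
Then $-(K_W+\Gamma)$ is ample, and
\[
\Gamma=E+N+\Gamma_0-J .
\]
Here $N\ge0$ has support exactly $E$, the coefficients of $\Gamma_0$ lie in $(0,1)$, and $J\ge0$ is $\pi$-exceptional. No two of $E$, $\Gamma_0$, $J$ have a common component.

Let $A\sim_\Q-(K_W+\Gamma)$ be general with small coefficients, and put $B=E+\Gamma_0+A$. Then $(W,B)$ is dlt, $\lfloor B\rfloor=E$, and
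\begin{equation}\label{KB}
K_W+B\sim_\Q J-N .
\end{equation}
Since $A+\delta E$ is ample for small $\delta>0$, the hypothesis of (F1) holds over $X$ and over $T$.

First run the program over $X$. It ends with $\rho:Y\to X$ on which $J_Y-N_Y$ is $\rho$-nef. By the negativity lemma $N_Y-J_Y\ge0$, so $J_Y=0$. Then $-N_Y$ is $\rho$-nef, so $E_Y$ is a union of fibres of $\rho$.

We claim that $\rho(E_Y)=Z$. The inclusion $\rho(E_Y)\subset Z$ is clear. By \eqref{KB}, $(W,B+N-J)$ and $(Y,B_Y+N_Y)$ have trivial log canonical class and are crepant to each other. The second is klt outside $E_Y$. So every component of $E$ has its centre in $E_Y$, which proves the claim.

Thus $Y\setminus E_Y\to X\setminus Z$ is a projective birational morphism of varieties of klt type. It is acyclic by Proposition \ref{prop:klt}. So it suffices to show that $(Y\setminus E_Y)_t$ is negligible.

Now continue the program over $T$. On every model $K+B\sim_\Q-N$. Hence every ray that is contracted is positive on $N$, and so on some component of $E$. By Lemma \ref{lem:step}(2), each birational step preserves both the image of $E$ in $T$ and the property that $(Y\setminus E)_t$ is or is not negligible. If the program ends with a Mori fibre space, we conclude by Lemma \ref{lem:step}(1). Otherwise $-N$ is nef over $T$ on the last model. Since $E$ meets the fibre over $t$, it contains this fibre, and $(Y\setminus E)_t$ is empty.
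\end{proof}

\section{The proof of Theorem \ref{thm:any}}

By (P1) we may assume $k$ uncountable. Let $P$ be smooth, connected and projective of dimension $n$. Let $D\ne0$ be an effective divisor and $U=P\setminus D$. Throughout the section we assume that some nef effective divisor $D'$ has the same support as $D$.

A {\em tail} is a morphism $g:C\to P$ from a connected projective nodal curve of arithmetic genus $0$, such that the set $g^{-1}(D)$ is a single smooth point $\infty$ of $C$.

\begin{prop}\label{prop:tail}
If a very general point of $P$ lies on a tail, then $U$ is negligible.
\end{prop}

\begin{proof}
After stabilization, the tails form a constructible subset in each of the stacks of one-pointed stable maps of genus $0$ and fixed degree. These stacks are proper with finite diagonal \cite{AO}. So they admit proper surjections from projective schemes, by \cite[Theorem 2.7]{EHKV} and Chow's lemma. There are countably many degrees. We therefore find an integral projective scheme $B$ and a family of stable maps $g:\sC\to P$ over $B$, with section $\infty$, such that the generic member is a tail and $g$ is surjective.

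We claim that $g^{-1}(D)\cap\sC_b$ is connected for every geometric point $b$. Pull the family back to a trait whose closed point maps to $b$ and whose generic point maps to the generic point of $B$. Then $g^*D'$ is an effective Cartier divisor, and its only horizontal component is $\infty$. Suppose that $g^{-1}(D)\cap\sC_b$ has a connected component $Q$ which does not contain $\infty$. The part of $g^*D'$ supported on $Q$ is an effective Cartier divisor $Q'$. It is trivial on the generic fibre, so it has degree $0$ on $\sC_b$.

On a component of $\sC_b$ contained in $Q$, the degree of $Q'$ equals that of $g^*D'$, so it is $\ge0$. On any other component it is $\ge0$, and it is $>0$ if the component meets $Q$. Such a component exists, because $\sC_b$ is connected and $Q\neq\sC_b$. This contradiction proves the claim.

Since $\sC_b$ is a tree, we can order its components not contained in $g^{-1}(D)$ so that each one meets the union of $g^{-1}(D)$ and of the preceding ones in exactly one point. So $\sC_b\setminus g^{-1}(D)$ is stratified by affine lines. By (P1) and (P2), $g^{-1}(U)$ is negligible. By (P4), so is $U$.
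\end{proof}

\begin{lem}\label{lem:bb}
Let $C$ be a smooth projective curve of genus $\gamma$, let $c\in C$, and let $g:C\to P$ be a morphism with $y=g(c)\in U$ and $-\deg g^*(K_P+D)>n\gamma$. Then there are
\begin{itemize}
\item a smooth projective curve $\bar T$ and a point $t_0\in\bar T$,
\item a sequence of point blow-ups $\sigma:\Sigma\to C\times\bar T$,
\item a morphism $G:\Sigma\to P$, whose restrictions to the general fibres over $\bar T$ are deformations $g'$ of $g$ with $g'(c)=y$ and $g'^*D=g^*D$,
\end{itemize}
such that the tree $F=\sigma^{-1}(c,t_0)$ is not contracted by $G$, and $y\in G(F)$. Moreover, either $G(F)\subset U$, or $y$ lies on a tail.
\end{lem}

\begin{proof}
The scheme of morphisms $g':C\to P$ with $g'(c)=y$ has dimension at least $-\deg g^*K_P-n\gamma$ at $g$ \cite[II.1.7]{Ko2}. Near $g$, the rule $g'\mapsto g'^*D$ maps it to the symmetric power of $C$ of dimension $\deg g^*D$. So the fibre through $g$ has positive dimension. Choose a smooth curve $T$ with a nonconstant map to this fibre passing through $g$, and let $\bar T$ be its smooth compactification.

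The rational map $C\times\bar T\dashrightarrow P$ contracts $\{c\}\times T$ and depends on the parameter. By the rigidity lemma \cite[1.6, 1.7]{KM} it is undefined at some point $(c,t_0)$. Resolve it by blowing up points over $\bar T\setminus T$. Then $F$ is not contracted. The strict transform of $\{c\}\times\bar T$ meets $F$ in a point $z$ with $G(z)=y$.

The horizontal components of $G^{-1}(D)$ lie over the points of $g^{-1}(D)$, so they miss $F$. The only vertical curve which meets $F$ and is not contained in it is the strict transform of $C\times\{t_0\}$. It meets $F$ in a single point $z_0$. Suppose that a connected component of $F\cap G^{-1}(D)$ does not contain $z_0$. Then it is a connected component of $G^{-1}(D)$. The part $Q$ of $G^*D'$ supported on it satisfies $Q^2=Q\cdot G^*D'\ge0$. This is impossible for a nonzero exceptional divisor. Hence $F\cap G^{-1}(D)$ is empty or connected.

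If it is not empty, take a shortest chain of components $F_1,\dots,F_m$ of $F$ from $z$ to $G^{-1}(D)$. Only $F_m$ meets $G^{-1}(D)$, and it is not contained in it. As $F$ is a tree and $F\cap G^{-1}(D)$ is connected, $F_m$ meets $G^{-1}(D)$ in one point. The chain is a tail through $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}(1)]
Suppose first that $r=1$, and write $D=D_1$. Then $-K_P$ is ample, so $P$ is rationally chain connected \cite[V.2.13]{Ko2}. Fix $x\in U$. Let $R_x$ be the set consisting of $x$ and of the points joined to $x$ by a chain of complete rational curves contained in $U$. Following a chain from $x$ to $D$, we find a morphism $g:\P^1\to P$ with $y=g(0)\in R_x$ whose image meets $D$. Choose one of minimal degree with respect to the ample divisor $-(K_P+D)$, and apply Lemma \ref{lem:bb}.

Suppose $G(F)\subset U$. The fibre of $\Sigma$ over $t_0$ is a tree of rational curves. It meets $G^{-1}(D)$, since the latter has a horizontal component. Take a shortest chain in this fibre from a point of $F$ over $y$ to $G^{-1}(D)$. The image of its last component meets both $R_x$ and $D$. This component is not in $F$, and $F$ has positive degree. So its degree is smaller than that of $g$, a contradiction.

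Hence $y$ lies on a tail. Attaching to it a chain from $x$ to $y$ in $U$, we get a tail through $x$. By Proposition \ref{prop:tail}, $U$ is negligible.

For general $r$, the open sets $P\setminus D_i$ cover $P\setminus\bigcap D_i$. Their intersections are the $P\setminus\sum_{i\in I}D_i$ with $I\neq\emptyset$. These are negligible by the case $r=1$. So their union is negligible, by the Mayer--Vietoris triangles. Finally $P$ is acyclic by (P4), so $\bigcap D_i$ is acyclic by (P2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}(2)]
Here $U$ is affine. Suppose first that the characteristic is positive. A general point $y\in U$ lies on a curve on which $K_P+D$ is negative. Composing its normalization with a high power of Frobenius multiplies the degree and preserves the genus. So Lemma \ref{lem:bb} applies. As $U$ contains no complete curve, $y$ lies on a tail, and we conclude by Proposition \ref{prop:tail}.

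In characteristic $0$, let $(Y,E)$ be a log resolution of $(P,D)$, obtained by blow-ups over $D$, with $E$ reduced and $Y\setminus E=U$. There is an ample effective divisor $H$ on $Y$ with support $E$. The class $K_P+D$ is not pseudo-effective, so neither is $K_Y+E$. Writing $E=(E-\epsilon H)+\epsilon H$ and moving the second term, we see that (F1) applies. Run the $(K_Y+E)$-program with scaling of a general divisor $\Q$-linearly equivalent to a large multiple of $H$. It ends with a Mori fibre space. Each ray $R$ that is contracted satisfies
\[
(K+E)\cdot R<0=(K+E+\lambda H)\cdot R
\]
for some $\lambda>0$. So $H\cdot R>0$, and a component of $E$ is positive on $R$. By Lemma \ref{lem:step}, $U$ is negligible.
\end{proof}

\section{The proof of Theorem \ref{thm:fano}}

\begin{proof}[Proof of (1) and (2)]
We stratify $X$ as Fujino does in his proof of rational chain connectedness \cite[Theorem 1.14]{Fu3}. By (P1) we may take $k=\C$. In both cases $X$ is a quasi-log scheme with $\omega=K_X+\Delta$; for (2) see \cite{Fu2}. Its non-qlc locus $X_0$ is $\Nlc(X,\Delta)$ in case (1), and is empty in case (2). Its strata are the components of $X$ and the (semi-)log canonical centres not contained in $X_0$. Order them as $W_1,\dots,W_m$ by increasing dimension, and put $X_j=X_0\cup W_1\cup\dots\cup W_j$. Then $X_m=X$. We use three facts.

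\begin{itemize}
\item[(a)] Since $-\omega$ is ample, $H^1(X,{\mathcal I}_{X_j})=0$ for the natural scheme structure on $X_j$. So $X_j$ is connected for $j\ge1$ \cite[\S6.3]{Fu1}.
\item[(b)] Outside $X_0$, the intersection of two strata is a union of strata \cite[\S6.3]{Fu1}. So $W_j\cap X_{j-1}$ is the union of $W_j\cap X_0$ and of the strata strictly contained in $W_j$. This is the non-qklt locus of the quasi-log structure induced on $W_j$ \cite[\S4]{Fu3}.
\item[(c)] The normalization $\nu:W_j^\nu\to W_j$ is an isomorphism outside this locus. There is a pair $(W_j^\nu,\Delta_j)$ with
\[
K_{W_j^\nu}+\Delta_j\sim_\Q\tfrac12\nu^*\omega,\qquad \Nklt(W_j^\nu,\Delta_j)=\nu^{-1}(X_{j-1}).
\]
This is \cite[Theorems 1.9 and 1.10]{Fu3}, applied with the ample divisor $-\frac12\nu^*\omega$.
\end{itemize}

If $X_{j-1}\neq\emptyset$, it meets $W_j$ by (a). Then
\[
X_j\setminus X_{j-1}\cong W_j^\nu\setminus\Nklt(W_j^\nu,\Delta_j)
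\]
is negligible by Theorem \ref{thm:nadel}. If $X_0=\emptyset$, the same theorem shows that $X_1=W_1$ is acyclic. By (P2), $X$ is acyclic when $X_0=\emptyset$, and $X\setminus X_0$ is negligible otherwise. Both assertions follow.
\end{proof}

\begin{proof}[Proof of (3)]
Let $B$ be a smooth projective geometrically connected curve over $\F_q$ with no rational point. Such curves exist by \cite[Theorem 1.2]{Po}. Let $\gamma$ be its genus, and let $L$ be a line bundle on $B$ of degree $>\max(0,2\gamma-2)$. Put
\[
\sE=\sO_B^{\oplus2}\oplus L^{\oplus3},\qquad P={\rm Proj}\,{\rm Sym}\,\sE ,
\]
and let $\xi$ be the tautological class. The three summands $L$ give sections $x_1,x_2,x_3$ of $\xi-L$. Let $f$ be the equation of a smooth plane quartic over $\F_q$, for example Fermat's if $q$ is odd and Klein's if $q$ is even. Let $X\subset P$ be defined by $f(x_1,x_2,x_3)=0$.

Locally over $B$, $X$ is the product of $B$ with a cone over the quartic whose vertex is a line. So $X$ is a geometrically connected Gorenstein fourfold. It is smooth in codimension $1$, hence geometrically normal. We have $K_P=-5\xi+K_B+3L$ and $X\sim4\xi-4L$, so
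\[
-K_X=(\xi+L-K_B)|_X .
\]
This is ample, because $\sE\otimes L\otimes K_B^{-1}$ is a sum of line bundles of positive degree. Since $X$ maps to $B$, it has no rational point.
\end{proof}

Over $\C$, the same construction with $\gamma>0$ gives a Fano fourfold $X$ with a section $B\to X$. Then ${\rm gr}_F^0H^1(X)\ne0$, so $X$ is not acyclic. Its non-lc locus is $B\times\P^1$, in agreement with (1).

\section{The proof of Theorem \ref{thm:kappa}}

Let $S=\prod_iH^0(\P^n,\sO(d_i))$, an affine space. Let $p:\sX\to S$ be the universal zero scheme and $\sU=\P^n_S\setminus\sX$. The scheme $\sX$ is a vector bundle over $\P^n$, so it is smooth. Put $w=n-r$ and $M=p_*\one_\sX$, and let $h$ be the hyperplane class. We use formula \eqref{hom} below, which describes morphisms of motives by cycles.

Write $h_c(\P^n_S/S)=\Lambda\oplus\Lambda'$, where
\[
\Lambda=\bigoplus_{i=0}^{w}\one(-i)[-2i],\qquad \Lambda'=\bigoplus_{i=w+1}^{n}\one(-i)[-2i].
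\]
Restriction gives $\iota:\Lambda\to M$, and the cycles $h^{w-i}$ on $\sX$ give $\rho:M\to\Lambda$. As $CH^j(S)=0$ for $j\ne0$, we have $\rho\iota=d_1\cdots d_r\cdot{\rm id}$. So $M=\Lambda\oplus M'$, where $M'$ is the kernel of $\rho$. Let $\pi$ be the projector onto $M'$. The localization triangle becomes
\begin{equation}\label{tri}
h_c(\sU/S)\to\Lambda'\to M'\xrightarrow{+1},
\end{equation}
and $\Lambda'\in\sN^\kappa(S)$.

\begin{lem}\label{lem:end}
We have $\End(M')=\Q\pi$, and $\pi$ is nonzero over the generic point of $S$.
\end{lem}

\begin{proof}
By \eqref{hom}, $\End(M)=CH_{\dim\sX}(\sX\times_S\sX)_\Q$. The part of $\sX\times_S\sX$ over the diagonal of $\P^n\times\P^n$ is $\sX$, which contributes one generator. The rest is a vector bundle over the complement of that diagonal, and on it the cycles in question have codimension $w$. It contributes at most $w+1$ generators. So $\dim\End(M)\le w+2$. Since $\dim\End(\Lambda)=w+1$, we get $\dim\End(M')\le1$. Over the generic point, $M'$ realizes to the primitive cohomology of a smooth complete intersection of positive dimension with $d_1\ge3$, and this is not zero.
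\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
Assume (1), and let $X_\eta$ be the generic fibre of $p$. The iterated Bloch--Srinivas argument \cite{BSr,Pa} gives, with rational coefficients,
\[
[\Delta_{X_\eta}]=\sum_{i<\kappa}h^{w-i}\times\gamma_i+\Gamma_\eta ,
\]
where $\Gamma_\eta$ is supported on $X_\eta\times A$ and $A$ has codimension $\ge\kappa$. The terms of the sum factor through $\rho$. Hence $\Gamma_\eta\pi=\pi$ over the generic point.

Let $\Gamma$ be the closure of $\Gamma_\eta$ in $\sX\times_S\sX$. By Lemma \ref{lem:end}, $\pi\Gamma\pi=\pi$ over all of $S$. By Lemma \ref{lem:supp} below, $\Gamma$ factors through an object of $\sN^\kappa(S)$. So $M'$ is a direct summand of such an object, and \eqref{tri} gives $h_c(\sU/S)\in\sN^\kappa(S)$. Restricting to a $k'$-point of $S$, we obtain (2).

Conversely, (2) and \eqref{tri} show that the primitive Chow motive of the generic complete intersection lies in $\sN^\kappa$. By \cite{BSo} its Chow groups vanish in dimension $<\kappa$, which is (1). Finally, if $\sum_i\binom{d_i+\kappa-1}{\kappa}\le n$, then (1) holds by \cite[Theorem 4.6]{ELV}.
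\end{proof}

\section{Motives over a base}\label{sec:mot}

We work with the constructible Beilinson motives of Cisinski and D\'eglise \cite[\S\S14--15]{CD1}. We use the six operations, the localization triangle, continuity with respect to limits of schemes, and invariance under finite radicial surjections. The functors $f^*$ and $f_!$ preserve the subcategories $\sN^\kappa$, since they preserve the generators. This gives (P3) and the last assertion of (P1). Property (P2) follows from the localization triangle and the octahedral axiom. The rest of (P1) follows from proper base change and the next lemma.

\begin{lem}\label{lem:fibre}
Let $M$ be a constructible motive over $S$. Suppose that for each point $s\in S$ there is a field $\Omega\supset k(s)$ with $M_\Omega\in\sN^\kappa(\Omega)$. Then $M\in\sN^\kappa(S)$.
\end{lem}

\begin{proof}
We may assume $S$ reduced. Let $\eta$ be a generic point of $S$. Membership of $M_\Omega$ in $\sN^\kappa(\Omega)$ is witnessed by finitely many schemes, morphisms and cones. By continuity it therefore holds over a finitely generated $k(\eta)$-subalgebra of $\Omega$. Restricting to a closed point, it holds over a finite extension of $k(\eta)$.

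By continuity again, there are an open neighbourhood $V$ of $\eta$ and a finite surjection $u:V'\to V$ with $u^*(M|_V)\in\sN^\kappa(V')$. After shrinking $V$, the map $u$ is a radicial map followed by an \'etale one. Since the coefficients are rational, $M|_V$ is a direct summand of $u_!u^*(M|_V)$. So it lies in $\sN^\kappa(V)$. We conclude by the localization triangle and noetherian induction.
\end{proof}

Let $k$ be algebraically closed. Let $a:A\to S$ be projective and $b:B\to S$ any morphism, with $B$ smooth over $k$ and of pure dimension. Adjunction, base change and purity identify the left side below with a Borel--Moore motivic homology group. Hence
\begin{equation}\label{hom}
\Hom\big(a_*\one_A,\ b_*\one_B(i)[2i]\big)=CH_{\dim B-i}(A\times_SB)_\Q .
\end{equation}
This is compatible with restriction to open subsets of $B$, with proper push-forward, and with composition of correspondences \cite{Ji}.

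\begin{lem}\label{lem:supp}
Suppose that $b$ is projective too, and that $\phi:a_*\one_A\to b_*\one_B$ is given by a cycle supported on $A\times_SB'$, with $B'\subset B$ closed of codimension $\ge\kappa$. Then $\phi$ factors through an object of $\sN^\kappa(S)$.
\end{lem}

\begin{proof}
Let $B_j$ be smooth projective alterations \cite{dJ} of the components of $B'$. Let $c_j\ge\kappa$ be the codimensions of these components, and $b_j:B_j\to S$ the structure maps. With rational coefficients, the cycle is a sum of push-forwards of cycles on the $A\times_SB_j$. By \eqref{hom}, $\phi$ factors through $\bigoplus_j b_{j*}\one(-c_j)[-2c_j]=\bigoplus_j h_c(B_j\times\A^{c_j}/S)$.
\end{proof}

The second assertion of (P4) is a motivic version of \cite[Corollary 1.2]{FR}.

\begin{proof}[Proof of (P4)]
Let $u:\one_X\to f_*\one_Y$ be the unit. Take a subvariety of $Y$ which is generically finite and dominant over $X$, and divide its class by its degree. By \eqref{hom} this defines $r:f_*\one_Y\to\one_X$ with $ru={\rm id}$. So $h_c(X)$ is a direct summand of $h_c(Y)$, which proves the first assertion.

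Now let $Y$ be smooth. The cone of $u$ is the image of the projector $e={\rm id}-ur$, a class in $CH_{\dim Y}(Y\times_XY)_\Q$. Over the generic point of the second factor, $e$ is a zero-cycle of degree $0$ on the generic fibre of $f$, extended to $k(Y)$. It vanishes, since this fibre is geometrically rationally chain connected. So $e$ is supported on $Y\times_XB'$ for a proper closed subset $B'\subset Y$. By Lemma \ref{lem:supp}, the image of $e$ lies in $\sN^1(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coh}]
The Hodge and $\ell$-adic realizations commute with the six operations \cite{Tu,CD2}. They therefore send $h_c(W)$ to the cohomology of $W$ with compact supports. The properties in (1) and (2) are stable under cones, shifts and direct summands. They hold for the generators $h_c(W\times\A^\kappa)$ of $\sN^\kappa(k)$. Indeed, ${\rm gr}^i_FH^*_c(W)=0$ for $i<0$, and the eigenvalues of Frobenius on $H^*_c(\overline W,\Q_\ell)$ are algebraic integers by Deligne's theorem \cite{De}. For the last assertion, apply the same argument to the cone of $\one\to h_c(\bigcap D_i)$ and use the trace formula.
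\end{proof}

\end{document}
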